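# Periodic Solutions to the Garnier System in Two Variables and Paths in the Curve Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential growth rate of the number of periodic solutions to the Garnier system in two variables along every pseudo-Anosov loop. The rate is an algebraic number, computable from the loop and independent of the parameters. In contrast with Painlevé VI, it is always strictly larger than the dilatation. The proof rests on an exact intersection formula on the character variety of the five-punctured sphere, written as a sum over paths in the curve graph, and on a pushdown automaton generating those paths.

## 1 Introduction

The nonlinear monodromy of an isomonodromy equation is an action of a mapping class group on a character variety. Questions about the branching of solutions thus become questions in algebraic dynamics. For the sixth Painlevé equation this translation has been very successful. Iwasaki and Uehara counted the solutions periodic along a Pochhammer loop [IU1], and then along all non-elementary loops [IU2]. Cantat and Loray [CL] identified the entropy with the logarithm of the dilatation of the loop, regarded as a mapping class of the four-punctured sphere.

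These results depend on the phase space being a surface. The next equation, the Garnier system in two variables, has a phase space of dimension four. Its algebraic solutions have been studied in [CM, LLL], and Hadari [H] determined the growth of the degrees of polynomial functions under a mapping class. In dimension four, however, periodic points are governed by the second dynamical degree, which measures the growth of surfaces. Such intermediate degrees are known for few maps with indeterminacy, chiefly monomial maps and regular polynomial automorphisms (see [X, §1.2]), and a dynamical degree may even be transcendental [BDJ]. Two problems therefore arise.

- At what rate does the number of periodic solutions to the Garnier system grow with the period?
- Is this rate still the dilatation? If not, what kind of number is it?

In this article we answer both questions for every pseudo-Anosov loop. The results are stated in Section 2 and proved in four stages. First, after some topological preparation (Section 3), we count the characters with prescribed traces on two pants decompositions (Section 4) and relate the count to dynamical degrees (Section 5). Secondly, the paths occurring in the count are generated by an induction on interval exchanges (Section 6). Thirdly, this induction is read as a pushdown automaton, which shows that the second dynamical degree is algebraic and exceeds the first (Section 7). An example is computed in Section 8. Finally, we pass from degrees to periodic solutions (Section 9).

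## 2 Main Result

The Garnier system in two variables describes isomonodromic deformations of rank two Fuchsian connections with poles at $0,1,\infty,t_1,t_2$. The fundamental group of its domain is the pure mapping class group of the five-punctured sphere $S$, so we identify a loop with a mapping class $\varphi$.

For $\theta\in\mathbb C^5$ let $\mathcal R=\mathcal R(\theta)$ be the variety of $SL_2(\mathbb C)$-characters of $\pi_1(S)$ with trace $\theta_i=e_i+e_i^{-1}$ at the $i$-th puncture. It is an irreducible affine variety of dimension four [W]. The loop acts by an automorphism $f$ of $\mathcal R$, normalized by $\operatorname{tr}_c\circ f=\operatorname{tr}_{\varphi c}$. If $L$ is a big and nef class on a projective model of $\mathcal R$, the dynamical degrees of $f$ are
$$\lambda_k(f)=\lim_{n\to\infty}\bigl(L^{4-k}\cdot (f^{n*}L)^k\bigr)^{1/n}.$$

Let $\mathbf{Wall}$ be the set of $\theta$ for which some $\theta_i=\pm2$ or some product $e_1^{\pm1}\cdots e_5^{\pm1}$ equals $1$. Outside $\mathbf{Wall}$ the family $\mathcal R(\theta)$ is smooth. There the Riemann–Hilbert correspondence is a biholomorphism from the space of initial conditions onto $\mathcal R(\theta)$, conjugating the Poincaré return map to $f^{\pm1}$ [IIS]. Hence the isolated solutions of period $N$ correspond to the set $\mathrm{Per}_N(\theta)$ of isolated fixed points of $f^N$.

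**Theorem 2.1.** *Let $\varphi$ be a pseudo-Anosov loop with dilatation $\lambda$. There is an algebraic number $\Lambda$, depending only on $\varphi$ and satisfying $\lambda<\Lambda\le\lambda^2$, with the following properties.*

1. *For every $\theta\in\mathbb C^5$, the dynamical degrees of $f$ are $1,\ \lambda,\ \Lambda,\ \lambda,\ 1$.*
2. *For every $\theta\notin\mathbf{Wall}$, counting with or without multiplicity,*
$$\limsup_{N\to\infty}\bigl(\#\,\mathrm{Per}_N(\theta)\bigr)^{1/N}=\Lambda .$$

*For the pure braid $\sigma_1^2\sigma_3^2\sigma_2^{-2}$ we have $\lambda=5+2\sqrt6=9.898\ldots$, whereas $\Lambda=28.669\ldots$ is the largest root of $x^3-31x^2+67x-5$.*

The number $\Lambda$ comes from an exact formula. By a *curve* we mean an isotopy class of essential, non-peripheral simple closed curves on $S$. We write $\langle a,b\rangle$ for half the geometric intersection number. Distinct disjoint curves are *adjacent*. An ordered pair of them is a pants decomposition, or an *edge* of the curve graph. A *path* is a sequence $a_0,\dots,a_k$ with $k\ge1$ of successively adjacent curves such that $a_{j-1}\ne a_{j+1}$. Its *weight* is
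$$W=\prod_{0<j<k}\bigl(\langle a_{j-1},a_{j+1}\rangle-1\bigr).$$
The path *descends to* a curve $\gamma$ if $\langle a_0,\gamma\rangle>\dots>\langle a_k,\gamma\rangle=0$.

For pants decompositions $P=(\alpha,\alpha')$ and $Q=(\gamma,\gamma')$, let $\mathcal N(P,Q)$ be the number of points of $\mathcal R$ at which these four curves have prescribed generic traces.

**Theorem 2.2.** *If $\gamma$ meets both $\alpha$ and $\alpha'$, then for every $\theta$,*
$$\mathcal N(P,Q)=4\sum \langle a_0^*,a_1\rangle\;W\;\langle a_{k-1},\gamma\rangle\,\langle a_k,\gamma'\rangle .$$
*The sum is over all paths descending to $\gamma$ with $a_0\in\{\alpha,\alpha'\}$, and $a_0^*$ is the other curve of $P$.*

**Remark 2.3.** A map is *cohomologically hyperbolic* if its largest dynamical degree is attained only once. A loop that is not pseudo-Anosov preserves a trace function, so the product formula [DN] shows that it is not cohomologically hyperbolic. Thus $f$ is cohomologically hyperbolic exactly when $\varphi$ is pseudo-Anosov. In that case its periodic points are Zariski dense by [X, Theorem 7.1].

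**Remark 2.4.** The proof computes $\Lambda$ from a finite automaton that can be constructed by exact arithmetic in $\mathbb Q(\lambda)$. Unlike [IU1], it gives no closed formula for each $\#\,\mathrm{Per}_N(\theta)$, and we do not show that the upper limit is a limit.

## 3 Waves and Paths

We use the standard theory of curves and measured foliations [FLP]. A curve $b$ bounds a *large disc* $D_b$ with three punctures and a *small disc* $D'_b$ with two. The set $\mathrm{Lk}(b)$ of curves adjacent to $b$ is the set of slopes of the four-holed sphere $D_b$, on which $\langle\ ,\ \rangle$ is the absolute value of the determinant.

Between adjacent curves $b,c$ lies a pair of pants containing one puncture. The *wave* $\omega(b,c)$ is the essential arc in it with both ends on $b$. Every essential arc of $D_b$ is $\omega(b,c)$ for a unique $c$. The waves $\omega(b,a)$ and $\omega(b,c)$ can be made disjoint exactly when $\langle a,c\rangle\le1$, while $\omega(b,c)$ always meets $\omega(c,b)$. For distinct $a,c\in \mathrm{Lk}(b)$, the wave $\omega(b,c)$ meets $a$ in $2\langle a,c\rangle$ points. Hence:

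$(*)$ Apart from two end arcs, $\omega(b,c)$ consists of $\langle a,c\rangle$ essential arcs of $D'_a$, alternating with $\langle a,c\rangle-1$ copies of $\omega(a,b)$.

For a curve or measured foliation $\delta$, the number or measure of its arcs in $D_b$ of type $\omega(b,c)$ is
$$w_\delta(b,c)=\max\{0,\ \langle b,\delta\rangle-\langle c,\delta\rangle\}.$$
If $\delta$ is a curve meeting $b$ and $a\in\mathrm{Lk}(b)$, counting intersections arc by arc gives
$$\langle a,\delta\rangle-\langle b,\delta\rangle=\sum_{c\in \mathrm{Lk}(b)}\bigl(\langle a,c\rangle-1\bigr)\,w_\delta(b,c).\tag{3.1}$$

**Lemma 3.1.** *Let $\gamma,\gamma'$ be adjacent curves.*

1. *A path with $W>0$ and $\langle a_{k-1},\gamma\rangle>\langle a_k,\gamma\rangle=0$ descends to $\gamma$.*
2. *Along a path descending to $\gamma$, the number $\langle a_j,\gamma'\rangle$ does not increase.*
3. *The sum of $W\langle a_{k-1},\gamma\rangle$ over the paths descending to $\gamma$ with first edge $(a,b)$ is $w_\gamma(a,b)$.*

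*Proof.* In assertion (1), suppose $w_\gamma(a_j,a_{j+1})>0$. Since $\langle a_{j-1},a_{j+1}\rangle\ge2$ and $\gamma$ is simple, $w_\gamma(a_j,a_{j-1})=0$. Then (3.1) gives $w_\gamma(a_{j-1},a_j)>0$, and we conclude by downward induction. Assertion (2) holds because $\omega(a_j,a_{j+1})$ meets $\omega(a_{j+1},a_j)$. Assertion (3) follows from (3.1) by induction on $\langle b,\gamma\rangle$. $\square$

## 4 Blowing Up at Infinity

We prove Theorem 2.2. Its first step is a leading-term computation of the kind made in [MS]. Weights similar to $W$ occur in Ohtsuki's count of ideal points for two-bridge knots [O].

Let $\Gamma\subset\mathbb C^\times$ be generated by $-1$ and the $e_i$. Fix generic traces on $\alpha,\alpha'$ whose eigenvalues $m,m'$ satisfy $m,m',mm',m/m'\notin\Gamma$. The three pairs of pants then carry irreducible, hence rigid, representations. So the characters with these traces form a torus $(\mathbb C^\times)^2$, with the two twist parameters as coordinates. The number $\mathcal N(P,Q)$ is the total order of the poles of $\operatorname{tr}_{\gamma'}$ on a generic level curve $\mathcal C=\{\operatorname{tr}_\gamma=\tau\}$ of this torus.

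Let $\mathcal V$ be a two-dimensional local complete intersection and $\varepsilon$ a function on it that is not a zero divisor. Put $E=\operatorname{diag}(\varepsilon,1)$. A family of characters on $\{\varepsilon\ne0\}$ has *type $b$* if it is obtained by gluing $R$ to $E^{-1}R'E$, where

- $R$ and $R'$ are representations of $\pi_1(D_b)$ and $\pi_1(D'_b)$, holomorphic on all of $\mathcal V$;
- $R(b)=R'(b)$ is diagonal, with eigenvalues outside $\Gamma$ along $\varepsilon=0$.

The second condition makes $R$ and $R'$ irreducible along $\varepsilon=0$. For $c\in\mathrm{Lk}(b)$, let $g_c$ be a loop around the puncture between $b$ and $c$, and put $\xi_c=R(g_c)_{21}$.

A curve $\delta$ with $\langle b,\delta\rangle=n>0$ is a word $g_1h_1\cdots g_nh_n$, where the $g_j$ are waves in $D_b$ and the $h_j$ are essential arcs in $D'_b$. Modulo $\varepsilon$, the matrix $\varepsilon E^{-1}R'(h_j)E$ has the single nonzero entry $R'(h_j)_{12}$, which is a unit by irreducibility. Each $g_j$ is some $g_c^{\pm1}$ multiplied on both sides by powers of $b$. Therefore
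$$\varepsilon^{\langle b,\delta\rangle}\operatorname{tr}_\delta\equiv\text{unit}\cdot\prod_c\xi_c^{\,w_\delta(b,c)}\pmod\varepsilon .\tag{4.1}$$
Two different $\xi_c$ occurring in this product have no common zero on $\varepsilon=0$, since the corresponding loops generate $\pi_1(D_b)$ together with $b$.

**Lemma 4.1.** *Let $y$ be an isolated common zero of $\varepsilon$ and $\xi_c$, of multiplicity $e$. Shrink $\mathcal V$ around $y$ and put $\mathcal V'=\{\xi_c=\varepsilon t\}\subset\mathcal V\times\mathbb C$. Then the family has type $c$ on $\mathcal V'$. For $d\in\mathrm{Lk}(c)-\{b\}$, the new function $\xi'_d$ and the trace $\operatorname{tr}_d$ restrict to the line $\{y\}\times\mathbb C$ as polynomials in $t$ of degrees $\langle b,d\rangle-1$ and $\langle b,d\rangle$.*

*Proof.* As $(\varepsilon,\xi_c)$ is a regular sequence, $\mathcal V'$ is a local complete intersection on which $\varepsilon=0$ is the line with multiplicity $e$.

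Conjugate the family by $E$. On $\pi_1(D'_b)$ it becomes $R'$, and $g_c$ becomes a matrix with off-diagonal entries $\varepsilon R(g_c)_{12}$ and $t$. These elements generate $\pi_1(D_c)$, so the representation of that group is holomorphic on $\mathcal V'$.

Modulo $\xi_c$ the matrix $R(c)$ is upper triangular. Its eigenvalues at $y$ differ from those of $R(b)$ by a factor in $\Gamma$, so they are distinct and lie outside $\Gamma$. Hence $R(c)$ is diagonalized by a holomorphic $U\in SL_2$ with $U_{21}$ divisible by $\xi_c$. The matrix $U'=EUE^{-1}$ is holomorphic on $\mathcal V'$ and lower triangular modulo $\varepsilon$. After a further conjugation by $U'$, the representation of $\pi_1(D'_c)$ is $E(U^{-1}RU)E^{-1}$. Exchanging the two basis vectors now gives a family of type $c$.

On the line, $\xi'_d$ is a nonzero constant times the $(1,2)$-entry of $\omega(c,d)$ computed before the conjugation by $U'$. Expand this wave according to $(*)$. The arcs in $D'_b$ give constant matrices with nonzero $(1,2)$-entry. The end arcs give lower triangular matrices with constant diagonal. So do the $\langle b,d\rangle-1$ copies of $\omega(b,c)$, and their $(2,1)$-entries are nonzero multiples of $t$. Thus the degree is exactly $\langle b,d\rangle-1$. The curve $d$ is a cyclic word with $\langle b,d\rangle$ arcs of each of the two kinds, which gives the degree of its trace. $\square$

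**Lemma 4.2.** *In the situation of Lemma 4.1, suppose $w=w_\gamma(b,c)>0$. The total order of the poles of $\operatorname{tr}_{\gamma'}$ on the branches of $\mathcal C$ through $y$ is*
$$e\sum W\langle a_{k-1},\gamma\rangle\langle a_k,\gamma'\rangle,$$
*summed over the paths descending to $\gamma$ with first edge $(b,c)$.*

*Proof.* By (4.1), these branches have total degree $ew$ over the $\varepsilon$-disc. On $\mathcal V'$ the function $\varepsilon^{\langle c,\gamma\rangle}(\operatorname{tr}_\gamma-\tau)$ restricts to a polynomial on the line. Its degree is $w$, by Lemma 4.1, (4.1) and (3.1). A zero of order $k$ accounts for degree $ek$ over the $\varepsilon$-disc. Hence every branch passes through a point of the line.

If $\langle c,\gamma\rangle>0$, these points are the zeros of the $\xi'_d$ with $w_\gamma(c,d)>0$. For each $d$ their total multiplicity is $e(\langle b,d\rangle-1)$, and induction on $\langle c,\gamma\rangle$ applies.

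If $\langle c,\gamma\rangle=0$, then $w=\langle b,\gamma\rangle$. For $c=\gamma'$ there is no pole. Otherwise all arcs of $\gamma'$ in $D_c$ have type $\omega(c,\gamma)$, and $\xi'_\gamma$ is a nonzero polynomial. For generic $\tau$ the branches avoid its zeros, so (4.1) gives the total order $ew\langle c,\gamma'\rangle$. $\square$

*Proof of Theorem 2.2.* Compactify the torus to $\mathbb P^1\times\mathbb P^1$. On each of the two sides where the twist about $a_0$ is $0$ or $\infty$, the family has type $a_0$. Let $t\in\mathbb C^\times$ be the twist about $a_0^*$.

Expand $\omega(a_0,a_1)$ along $a_0^*$ by $(*)$. This shows that $\xi_{a_1}$ is a Laurent polynomial in $t$ with extreme exponents $\pm\langle a_0^*,a_1\rangle$. Indeed its extreme coefficients are products of off-diagonal entries of arcs in a pair of pants and of entries of the matrix relating the eigenbases of $a_0$ and $a_0^*$. All of these are nonzero by irreducibility. Hence $\xi_{a_1}$ has $2\langle a_0^*,a_1\rangle$ zeros in $\mathbb C^\times$.

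By (4.1), the four corner coefficients of $\operatorname{tr}_\gamma$, with exponents $(\pm\langle\alpha,\gamma\rangle,\pm\langle\alpha',\gamma\rangle)$, are then nonzero. So $\mathcal C$ avoids the corners, and summing Lemma 4.2 over the four sides gives the formula. $\square$

## 5 Dynamical Degrees

Put $d_n=L^2\cdot(f^{n*}L)^2$ and $\Lambda=\lambda_2(f)$. Replacing $L$ in either factor by another big and nef class changes $d_n$ by a bounded factor. We write $\asymp$ for equality up to bounded factors as $n\to\infty$, and $C$ for constants independent of $n$. A *chain* is a path $c_1,c_2,c_3,c_4$ of four curves.

**Proposition 5.1.** *We have $\lambda_1(f)=\lambda_3(f)=\lambda$ and $\lambda^n=O(d_n)$. For fixed $P,Q$ we have $\mathcal N(P,\varphi^nQ)=O(d_n)$. If $P$ runs over the three edges of one chain and $Q$ over those of another, then*
$$d_n\asymp\sum_{P,Q}\mathcal N(P,\varphi^nQ).$$

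*Proof.* Let $H_c$ be the pull-back of a point of $\mathbb P^1$ by $\operatorname{tr}_c$. It is nef, $H_c^2=0$, and $\mathcal N(P,Q)=H_\alpha H_{\alpha'}H_\gamma H_{\gamma'}$. Each $H_c$ is bounded by a multiple of $L$, which gives $\mathcal N(P,\varphi^nQ)=O(d_n)$.

On a torus where the traces of $c_2,c_3$ are fixed, the trace of $c_1$ is a nonconstant function of one twist parameter, and that of $c_4$ of the other. So the sum of the $H_c$ over a chain is big. Three consecutive classes cut out twist orbits about $c_2$ or $c_3$. On a generic twist orbit about $c$, the function $\operatorname{tr}_\delta$ has degree $2\langle c,\delta\rangle$ by (4.1).

On the other hand, $\operatorname{tr}_\delta$ is a polynomial in fixed generators whose degree is at most proportional to the word length of $\delta$ (as in [H]). For $\delta=\varphi^{\pm n}c$ this length, and the intersection number with any fixed curve, are $\asymp\lambda^n$. Now take the first chain and the $\varphi^n$-image of the second. A product of three classes from one of them with a class from the other is therefore $O(\lambda^n)$, and it is $\asymp\lambda^n$ when the three are consecutive. This proves $\lambda_1=\lambda_3=\lambda$. Log-concavity of degrees gives $\lambda^n=O(d_n)$.

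For nef $M,M'$, the form $(x,y)=x\cdot y\cdot M\cdot M'$ has at most one positive eigenvalue by the Hodge index theorem. If $x,y,z,h$ are nef, $x,y,z$ are isotropic and $(y,h)>0$, then
$$(x,z)(y,h)\le2(x,y)(z,h)+2(y,z)(x,h).\tag{5.1}$$
To see this, scale $x,z,h$ to have product $1$ with $y$ and apply the triangle inequality to their differences in the negative semidefinite space $y^\perp$. If $(x,y)=0$, then $x$ is orthogonal to $y^\perp$ and $(x,z)(y,h)=(y,z)(x,h)$. The case $(y,z)=0$ is symmetric.

Let $L$ and $L'$ be the sums of the classes over the first chain and over the image of the second, so that $d_n\asymp L^2L'^2$. Apply (5.1) with $M=M'=h=L$ to the summands of $L'$. Their products with $h$ are all $\asymp\lambda^n$. So the terms of $L^2L'^2$ coming from non-consecutive pairs are bounded by those coming from consecutive pairs. Next apply (5.1) to the summands of $L$, taking for $M,M'$ a consecutive pair in $L'$ and $h=L'$. This gives the last assertion. $\square$

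By Theorem 2.2, $\Lambda$ is therefore independent of $\theta$. Log-concavity gives $\lambda\le\Lambda\le\lambda^2$.

## 6 Interval Exchanges

Let $F$ be the measured foliation with $\varphi F=\lambda F$. Up to Whitehead moves it has one prong at each puncture and one further singular point $z$ with three prongs. In the *generic case* it has no saddle connection. In the *special case* it has exactly one, joining $z$ to a puncture $o$. Collapsing that connection exhibits $\varphi$ as an affine map of a pillowcase with marked point $o$. We shall generate the paths along which $\langle\,\cdot\,,F\rangle$ decreases by a branching variant of Rauzy induction (compare [BL]).

A *diagram* is an interval $I$ transverse to $F$ whose top and bottom are divided into five *sides* in all. The leaves issuing from a side must go once around a puncture and return to that side in reverse order. Such a leaf segment is a *passage* through the side, and the transverse measure of the side is its *width*. In the special case the side belonging to $o$ may have width zero. We regard it as a limit of thin sides, and resolve any tie caused by the saddle connection by a small perturbation.

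Suppose both ends of $I$ are at $z$ and its bottom is a single side, belonging to a puncture $p$. The three prongs of $z$ land on the top. They cut the rest of $S$ into four regions, each containing one puncture by the Euler–Poincaré formula. So $I$ is a diagram with four top widths $\ell_1,\dots,\ell_4$, and we call it *based*.

For nonnegative integers $Z=(Z_1,Z_2,Z_3)$, let $b(Z)$ be the multicurve transverse to $F$ in these four regions that meets the $i$-th prong $2Z_i$ times. It has $h_i=Z_{i-1}+Z_i$ strands in the $i$-th region, where $Z_0=Z_4=0$. Thus
$$\langle b(Z),F\rangle=\tfrac12\sum\ell_ih_i .\tag{6.1}$$
Starting from a based diagram and a curve $b=b(Z)$, we repeat three moves.

**Run.** As long as $Z_1,Z_3>0$, subtract $(1,0,1)$ from $Z$. Each subtraction pushes the strand next to $I$ across $p$, and so traverses an edge of the curve graph. The run may be empty.

**Collapse.** Suppose $Z_1=0$. (The case $Z_3=0$ is its mirror image, and in a tie either may be used.) The passages through the first top side miss $b$, and we remove that side from $I$. Write
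$$\ell_1=k(\ell_2+\ell_3+\ell_4)+B,\qquad A+B=\ell_2+\ell_3+\ell_4,\qquad A>0,\quad B\ge0 .$$
A passage through the removed side followed by one through the old bottom acts as translation by $A+B$. Hence the new diagram has top widths $(t_1,t_2,t_3)=(\ell_2,\ell_3,\ell_4)$ and bottom widths $(A,B)$. A passage through $A$ contains $k+1$ passages through the old bottom, and a passage through $B$ contains $k+2$. We call this diagram a *junction*, with *weights* $(k+1,k+2)$ and *vector* $v=(X,Y)=(Z_2,Z_3)$. Put $|v|=X+Y$.

**Choice.** Choose a bottom side of positive width and take the first return to it. After sliding its ends to $z$ we have a based diagram, in which $b$ has new coordinates $Z$. To find them, follow the three prongs until they land on its top. They start with the values $X,Y,0$ at the two top division points and the bottom division point. A passage through the first, second or third old top side adds $X$, $X+Y$ or $Y$. The final values, in the order of the landing points, form $Z$.

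In the special case we add one convention. If a junction has its zero side at an end of the top, say $t_1=0$, we slide it along the neighbouring band to the middle. This changes neither $F$ nor $b$ and replaces $(X,Y)$ by $(X+Y,Y)$. From then on two prongs always land together, so the zero side never collapses and every later junction has $t_2=0$.

The *weight* of a sequence of moves is the product of the weights of the chosen sides. A diagram has *level* $n$ if its total width lies in $[\lambda^{-n},\lambda^{1-n})$. The next lemma is in the spirit of [BC].

**Lemma 6.1.** *The diagrams obtained from a given one by these moves, for all possible $Z$, are finite in number up to powers of $\varphi$.*

*Proof.* If we do not slide endpoints, each diagram is a subinterval $I$ of the initial one. The ends of its sides are joined to singular points by leaf segments that do not cross the interior of $I$.

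Work in the flat metric of $\varphi$, in which the initial interval may be taken polygonal. It is transverse to $F$ except at finitely many points where it may touch $o$. If $I$ has level $n$, then $\varphi^{-n}I$ has bounded length and width at least $1$. By minimality of $F$, every leaf segment of some fixed length crosses it. Hence every side of $\varphi^{-n}I$ consists of boundedly many transverse arcs of bounded length, with ends on prong segments of bounded length. Such arcs have only finitely many possible measures.

So there are finitely many systems of widths up to powers of $\lambda$. Two diagrams with the same system differ by an element of the stabilizer of the projective class of $F$, in which $\langle\varphi\rangle$ has finite index. $\square$

In particular the nonzero widths in any one diagram are comparable, the total width decreases geometrically, and the level is comparable with the number of moves.

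At a junction, let $s$ be the curve around the two bottom punctures. Let $s'$ and $s''$ be the curves around the first two and the last two top punctures.

**Lemma 6.2.** *At a junction, every primitive vector $(X,Y)\ge0$ represents a curve $b\in\mathrm{Lk}(s)$, with $\langle b,s''\rangle=X$ and $\langle b,s'\rangle=Y$. A neighbour of $b$ in the run just before or just after the junction is different from $s$. For each choice, $(X,Y)\mapsto(Z_2,Z_1-Z_3)$ is given by a matrix in $GL_2(\mathbb Z)$.*

*Proof.* The vectors $(1,0)$ and $(0,1)$ represent $s'$ and $s''$, and $(X,Y)$ is the slope of $b$ in this basis. The neighbours in question have a bottom puncture in their large disc, whereas $s$ does not.

Now fill in the puncture of the chosen side, and let $q_1,\dots,q_4$ be the new top punctures. Runs do not change the slope of $b$ on this four-punctured sphere. In the basis formed by the curves around $q_1q_2$ and $q_2q_3$, its coordinates are $Z_1-Z_3$ and $Z_2$ up to sign. Since $s',s''$ form another basis and $Z$ depends linearly on $(X,Y)$, the last assertion follows. $\square$

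If $X,Y>0$, every passage through a top side meets $b$, so the next run is nonempty. An empty run therefore starts and ends with a bounded vector. By (6.1) and Lemma 6.1, only boundedly many empty runs can occur in succession.

**Proposition 6.3.** *Let $(a,b)$ be an edge with $w_F(a,b)>0$. There is a based diagram in which $b=b(Z)$ and $a=b(Z+(1,0,1))$. The moves starting there generate exactly the paths of positive weight with first edge $(a,b)$ along which $\langle\,\cdot\,,F\rangle$ decreases. The weight of such a path is the total weight of the sequences of moves generating it.*

*Proof.* Put $F$ in standard position with respect to the pants decomposition $(a,b)$. Then $z$ lies between $a$ and $b$, on the boundary of the band of waves $\omega(a,b)$. A transverse loop at $z$ around the puncture of this band is the required diagram, and the passages through its bottom correspond to these waves.

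Consider a wave $\omega(b,c)$ of $F$. By $(*)$ it contains $\langle a,c\rangle-1$ passages through the bottom. After a collapse, this number is the sum of its numbers of passages through $A$ and through $B$, each multiplied by the corresponding weight. Continue through all choices and empty runs until $Z_1,Z_3>0$. In such a diagram a passage through the bottom is a complete wave, of the type corresponding to the next edge of the run. By (6.1), almost every wave of that type is such a passage. So $\langle a,c\rangle-1$ is the total weight of the sequences whose next edge is $(b,c)$. Induction completes the proof. $\square$

## 7 Pushdown Automaton

Given finitely many initial edges with $w_F>0$, let
$$S_n=\sum\text{weight}\cdot|v|,$$
summed over the sequences of moves that start from these edges and end at a junction of level $n$.

We also regard the moves as a Markov chain, choosing a bottom side with probability proportional to its weight times its width. These two products add up to the width of the preceding based diagram. Hence a sequence that raises the level by $n$ has probability $\asymp\text{weight}\cdot\lambda^{-n}$.

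**Proposition 7.1.** *The following estimates hold.*

1. *For any initial edges, $S_n\le Cd_n$.*
2. *Fix $K\ge1$ and start at a junction of level $0$ with $|v|>K$. The sequences that first reach a vector of size at most $K$ at level $n$ have total weight at most $Cd_n/|v|$, with $C$ independent of $v$.*
3. *If the initial edges are all those with $w_F>0$ issuing from the curves of a chain, then $\limsup S_n^{1/n}=\Lambda$.*

*Proof.* We first show assertion (1). The sequences ending at level $n$ have total weight $O(\lambda^n)$, so those ending with a bounded vector contribute $O(d_n)$. Any other sequence ends with a nonempty run, at the $\varphi^n$-image of a junction from a finite list. By Lemmas 6.2 and 3.1(1), its path descends to the corresponding curve $\varphi^ns$. Apply Theorem 2.2 with a fixed $a_0^*\ne a_1$ and with $Q=\varphi^n(s,s')$ and $Q=\varphi^n(s,s'')$. The last factors in the formula are $Y$ and $X$, so Proposition 5.1 gives the bound.

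For assertion (2) we reverse the paths, which preserves their weights. A reversed path starts with the $\varphi^n$-image of an edge from a finite list. It descends to the curve $s$ of the initial junction and ends at the curve with vector $v$. The same application of Theorem 2.2 gives the bound for large $n$. For bounded $n$, $|v|$ is bounded and there is nothing to prove.

For assertion (3) we use Proposition 5.1 with a suitable second chain $c_1,\dots,c_4$. In the generic case any chain will do. In the special case let $c_1,c_3$ surround two straight arcs of the pillowcase that issue from one corner, have adjacent Farey slopes, and miss $o$. Among three mutually adjacent slopes at most one arc passes through $o$, so such arcs exist. Their images under high powers of $\varphi$ are straight and nearly parallel to $F$, hence carried by the invariant train track of $F$.

In either case let $c\in\{c_1,c_3\}$. For large $j$, the curve $\varphi^jc$ is carried by each of the finitely many diagrams of level $0$, with widths projectively close to those of $F$ and satisfying the same ties. So the proof of Proposition 6.3 applies to the paths descending to $\gamma=\varphi^nc$, up to level $n-C$.

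Every edge of the second chain contains $c_1$ or $c_3$, and we use its image as $\gamma$ in Theorem 2.2. Cut each sequence at the end $(a,b)$ of its first nonempty run beyond level $n-C'$, where $C'$ is a large constant. By Lemma 3.1(2) and (3), its continuations contribute at most
$$C\cdot\text{weight}\cdot w_\gamma(a,b)\,\langle b,\gamma'\rangle\le C\cdot\text{weight}\cdot|v| .$$
Hence $d_n\le C\sum_{|j-n|\le C}S_j$, which together with assertion (1) proves the claim. $\square$

We now store the vector on a stack. Every positive primitive vector is uniquely of the form $T_k\cdots T_1\binom11$, where each *letter* $T_i$ is $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ or $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. We regard $T_k$ as the top of the stack. The *state* consists of the widths up to powers of $\lambda$, and the weights. The vectors $(1,0)$ and $(0,1)$ are recorded in the state.

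A choice with matrix $G\in GL_2(\mathbb Z)$ is carried out as follows. While some row of $G$ has entries of opposite signs, pop the top letter $T$ and replace $G$ by $GT$. This is Euclid's algorithm on that row, so it stops after boundedly many steps. If the stack becomes empty, evaluate directly. Otherwise the sign of $Z_1-Z_3$, and hence the next junction, is now known. The next vector is obtained from the remaining stack by a nonnegative unimodular matrix. After passing to the mirror diagram if necessary, this matrix is a word in the letters, and we push it.

With its intermediate states, this is a pushdown automaton with finitely many states. The maps $(X,Y)\mapsto(|X-kY|,Y)$ that occur in it resemble those of random Fibonacci sequences, whose average growth rate was shown to be algebraic by Rittaud [R].

**Proposition 7.2.** *The number $\Lambda$ is algebraic.*

*Proof.* Give each step its weight times $\zeta^j$, where $j$ is the increase of level. Let $M$, $P_T$, $D_T$ be the matrices, indexed by states, of the steps that leave the stack unchanged, push $T$, and pop $T$. The generating series $\mathcal G(\zeta)$ of the computations that return to their initial stack without ever popping it satisfies
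$$\mathcal G=1+M\mathcal G+\sum_TP_T\,\mathcal G\,D_T\,\mathcal G .$$
Every sufficiently long computation raises the level. So this is a proper algebraic system, and $\mathcal G$ is algebraic over $\mathbb Q(\zeta)$ [CS]. The same holds for the analogous series $\mathcal G_0$ at the empty stack.

The computations from the empty stack to the stack $T_k\cdots T_1$ have series $\mathcal G_0P_{T_1}\mathcal G\cdots P_{T_k}\mathcal G$. Since $|v|$ is linear in $T_k\cdots T_1$, the series $\sum S_n\zeta^n$ is a linear combination of the entries of
$$(\mathcal G_0\otimes1)\Bigl(1-\sum_TP_T\mathcal G\otimes{}^tT\Bigr)^{-1}.$$
It is therefore algebraic over $\mathbb Q(\zeta)$. Its radius of convergence is the modulus of a singular point, hence algebraic, and it equals $1/\Lambda$ by Proposition 7.1(3). $\square$

It remains to show that $\Lambda\ne\lambda$. In the special case we restrict attention to the junctions with $t_2=0$, which are closed under the moves. Such junctions exist, because successive choices can avoid the finitely many points where the saddle connection crosses the initial interval.

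**Lemma 7.3.** *From each junction there is a sequence of choices that pops no letter of the initial stack and pushes a word whose matrix has four positive entries.*

*Proof.* We have $B\ne t_3$, since $F$ has no closed leaf. Inequalities between linear forms are understood coefficientwise. We claim:

(a) If $B<t_3$, the choice $A$ gives $Z=(X,Y,kY)$ with $k\ge1$, and its first two top widths are $t_1,t_2$.

(b) If $B>t_3$, the choice $A$ gives $Z_2\ge X+Y$, and the choice $B$ gives $Z_3=Y$ and $Z_1,Z_2\ge X$.

In case (a) the first two prongs land at once, and the third passes only through $B$ and the last top side.

In case (b), consider first the choice $A$. The second prong does not land at once. If the first prong lands at once, it is the leftmost. If the third lands after a single passage through the first top side, it is the rightmost, and it cannot begin with the last top side. So the coefficients of the middle value $Z_2$ add up to at least $2$. They are coprime by Lemma 6.2, hence both positive. For the choice $B$, the second prong lands at once and is the rightmost, while the third begins with the first or second top side. This proves the claim.

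The mirror statements also hold, and $B<t_3$ and $A<t_1$ cannot hold together. So some choice always has $Z_2\ge X+Y$. By unimodularity the coefficients of $Z_1-Z_3$ do not then have opposite signs. This choice pushes at least one letter and pops none.

Make $N$ such choices, with $N$ large. If both letters have been pushed, we are done. Otherwise, up to mirror image, $(X,Y)=(x+N'y,y)$, where $N'\ge N$ and $(x,y)$ is the initial vector.

While $B<t_3$, choose $A$. By (a) the right end collapses, the vector becomes $(X-kY,Y)$, and $t_1$ is unchanged. Since the total width decreases geometrically, this happens only boundedly often, and for large $N$ the initial stack is untouched. When $B>t_3$, choose $B$. By (b) we have $Z_2\ge X$ and $Z_1-Z_3\ge X-Y$, and both forms have positive coefficients in $x$ and $y$. $\square$

Fix one such word for each junction and call it a *block*. A block at least doubles $|v|$.

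**Proposition 7.4.** *We have $\Lambda>\lambda$.*

*Proof.* Assume the contrary, so that $\lambda^{-n}d_n=e^{o(n)}$. Call a state *free* if, with positive probability, the Markov chain started there never pops a letter of its initial stack. This does not depend on the content of the stack. There are two cases.

*Case 1: for every $k$ there are a junction and a stack of $k$ blocks from which no free state can be reached before the stack is exhausted.* Fix $\eta>0$. From any state that is not free, the top letter is popped within some fixed number $C_\eta$ of steps with probability at least $1-\eta$. Our stack has at most $Ck$ letters. So it is exhausted within $CC_\eta k$ steps with probability at least $(1-\eta)^{Ck}$. Its vector has size at least $2^k$, and Proposition 7.1(2) gives
$$(1-\eta)^{Ck}\le 2^{-k}e^{o(k)} .$$
This is false for small $\eta$.

*Case 2: for some $k$, a free state can be reached from every junction and every stack of $k$ blocks before that stack is exhausted.* From any junction, push $k+1$ blocks and then go to a free state without touching the first. Thus there are constants $c>0$ and $m$ with the following property. From any junction, with probability at least $c$, the chain pushes a block within $m$ choices and never pops it or anything below it.

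Start at a junction with a positive vector, and let $\mathcal E$ be the event that the initial stack is never popped. Its probability is at least $c$. Call a time $jm$ *good* if the event of the previous paragraph occurs from that time on. By the Markov property, the probability that $\mathcal E$ occurs and $jm$ is good is at least $c^2$. Different good times leave disjoint blocks on the stack. By Jensen's inequality, the expectation of $|v|$ after $nm$ choices is at least $c\,2^{c^2n}$. But Proposition 7.1(1) bounds it by $e^{o(n)}$, a contradiction. $\square$

Propositions 5.1, 7.2 and 7.4 establish assertion (1) of Theorem 2.1, together with the stated properties of $\Lambda$.

## 8 An Example

Represent $S$ as the quotient of $\mathbb R^2$ by the point reflections in $(\frac12+\mathbb Z)\times\frac12\mathbb Z$, with $o$ the image of $\mathbb Z^2$. The braids $\sigma_2^{-2}$ and $\sigma_1^2\sigma_3^2$ are the horizontal shear by $4$ and the vertical shear by $2$. Their product has linear part $\left(\begin{smallmatrix}9&4\\2&1\end{smallmatrix}\right)$, so $\lambda=5+2r$ with $r=\sqrt6$. As $\Lambda$ is unchanged by conjugation and inversion, we may take $F=|dx-(2+r)\,dy|$.

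We omit the zero side from the notation, so that $X,Y$ are the numbers of strands over the two remaining top sides of a junction. The parallelogram with vertices $(0,0),(1,0),(0,-1),(-1,-1)$ is a fundamental domain. Its vertical diagonal is a junction $J$ with top $(1,r+1)$ and bottom $(r+1,1)$. Let $J'$ have top $(1,1)$ and bottom $(r-1,3-r)$. Put $e=\lambda^{-1}=5-2r$ and $g=e(r+1)=3r-7$. The first return maps give the following table.

| junction, choice | top widths | strand numbers | next junction | next vector | its weights |
|---|---|---|---|---|---|
| $J,\ A$ | $(1,1,r-1)$ | $(X,2Y,Y)$ | $J'$ | $(X-Y,Y)$ | $(2,1)$ |
| $J,\ B$ | $(3-r,e,g)$ | $(2Y,3X+6Y,2X+5Y)$ | $eJ$ | $(3X+4Y,2X+3Y)$ | $(2,3)$ |
| $J',\ A$ | $(1,e,g)$ | $(X,3Y,2Y)$ | $eJ$ | $(3Y-X,2Y-X)$ | $(3,4)$ |
| $J',\ B$ | $(e,e,g)$ | $(Y,3X+2Y,2X+2Y)$ | $eJ$ | $(3X+Y,2X+Y)$ | $(1,2)$ |

The table is valid when $Y\le X\le2Y$ at $J$ and $X\le Y$ at $J'$, and the moves preserve these conditions.

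Let $c_2$ be the curve with vector $(1,1)$ at $J$, and let $c_3=s$. The choice $A$ leads from $c_2$ along one edge to the curve $c_1$ with vector $(0,1)$ at $J'$. The central symmetry of the parallelogram preserves $F$ and exchanges $c_2$ and $c_3$. Let $c_4$ be the image of $c_1$, so that $c_1,\dots,c_4$ is a chain.

At a junction, every wave $\omega(b,c)$ with $c\ne s$ passes through a bottom side. For $b=c_1$ and $b=c_2$ we have $w_F(b,s)=0$ at their respective junctions, by (6.1). So the table and its symmetric image generate all the initial edges required in Proposition 7.1(3).

Start at $J$ with vector $(1,1)$. Let $p_n$, respectively $q_n$, be the weighted sum of the vectors arriving at $e^nJ$, including the weight of a final choice $A$, respectively $B$. With $p_0=q_0=\binom11$, the table gives
$$p_{n+1}=\begin{pmatrix}-3&22\\-4&17\end{pmatrix}p_n+\begin{pmatrix}6&8\\4&6\end{pmatrix}q_n,\qquad q_{n+1}=\begin{pmatrix}-2&28\\-4&22\end{pmatrix}p_n+\begin{pmatrix}9&12\\6&9\end{pmatrix}q_n .$$
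By induction $p_n=\binom{y_n}{x_n}$ and $q_n=\binom{z_n}{y_n}$, where the column $(x_n,y_n,z_n)$ is multiplied at each step by
$$\begin{pmatrix}17&2&4\\22&5&6\\28&10&9\end{pmatrix}.$$
This positive matrix has characteristic polynomial $x^3-31x^2+67x-5$, and $\Lambda$ is its spectral radius.

## 9 Counting Periodic Solutions

This section uses only the gap $\lambda_2>\lambda_1=\lambda_3$ and the fact that $f$ is an automorphism of a smooth affine variety. We adapt the construction of De Thélin and Vigny [dTV]. The idea of obtaining integrability from heights is due to Jonsson and Reschke [JR].

Assume first that $\theta\notin\mathbf{Wall}$ is algebraic. Embed $\mathcal R$ in $\mathbb C^m$ over a number field and extend $f$ to a polynomial map. Let $L_j$ be the pull-back of the hyperplane class by $f^j$, and now take $d_N=L_0^2L_N^2$. Put
$$u_j=\log(1+\|f^jx\|^2),\qquad \nu_N=d_N^{-1}(dd^cu_0)^2\wedge(dd^cu_N)^2,$$
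with $dd^c$ normalized so that $\nu_N$ is a probability measure.

**Lemma 9.1.** *There are intervals $J_N\subset[0,N]$ of length $N-o(N)$ such that $\int u_j\,d\nu_N\le C$ for all $j\in J_N$.*

*Proof.* Equip $L_j$ with its standard integral model and the Fubini–Study metric. This gives a nef hermitian line bundle $\bar L_j$ on the closure of the graph of the iterates involved. Put $H_j=\bar L_j\bar L_0^2\bar L_N^2/d_N$. Computing with the section defining the hyperplane at infinity and using nefness, we get $\int u_j\,d\nu_N\le CH_j$. We use two known results.

- Xie [X, §3] proves that, with $\mu_i=\lambda_i/\lambda_{i-1}$ and $0<\eta<1$, the class $L_{2k}+(\mu_i\mu_{i+1})^kL_0-(\eta\mu_i)^kL_k$ is big for large $k$.
- Song [S] proves that the arithmetic degrees $\bar L_0^{5-i}\bar L_N^i$ grow at the exponential rate $\max(\lambda_i,\lambda_{i-1})$.

Here $\mu_2>1$ and $\mu_2\mu_3=1$, so $L_k+L_{-k}-3L_0$ is big for some $k$. A multiple of it has a nonzero integral section, whose norm is bounded. Pull this section back by $f^j$ and intersect with $\bar L_0^2\bar L_N^2$. This gives
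$$H_{j+k}+H_{j-k}\ge3H_j-C,$$
with $C$ independent of $j$ and $N$. Song's theorem gives $H_0,H_N\le e^{o(N)}$. The same bound holds within distance $k$ of $0$ and $N$, since there $L_j$ is bounded by a fixed multiple of $L_0$ or $L_N$. The discrete maximum principle now yields
$$H_j\le C+e^{o(N)}\bigl(2^{-j/k}+2^{-(N-j)/k}\bigr),$$
which proves the lemma. $\square$

Put $n=\#J_N$. Along a subsequence, the averages $\frac1n\sum_{j\in J_N}f^j_*\nu_N$ converge to an invariant probability measure $\mu$ with $\int u_0\,d\mu<\infty$.

**Lemma 9.2.** *The entropy of $\mu$ is at least $\log\Lambda$.*

*Proof.* Fix large integers $q,k$ and a large radius $R$. Put $\delta=R^{-c}$, with $c$ large in terms of $q$ and $k$. Partition $\mathbb C^m$ into the shells $2^{i-1}R\le\|x\|<2^iR$ for $i\ge1$ and finitely many cells of diameter less than $\delta$ in $\|x\|<R$, all with $\mu$-null boundaries. Each shell lies in the ball $B(0,2^iR)$, and each small cell in a ball of radius $\delta$.

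Consider a cylinder $E$, defined by prescribing the cell of $f^jx$ for $j\in J_N$. Let $w_j$ be $f^jx$ in the coordinates that make the corresponding ball the unit ball. Put
$$E'=\{\|w_j\|<2\text{ for all }j\in J_N\},\qquad\Omega=\sum_{j\in J_N}dd^c\|w_j\|^2 .$$

We first bound $\nu_N(E)$ by the volume of $E'$. Let $M$ be the supremum of $u=u_0+u_N$ on $E'$, and put $\psi=\sum\|w_j\|^{2n}$. The set $\{M(\psi/n-1)<u\}$ in $E'$ contains $E$ and lies in $\{\psi<2n\}$. The latter set is relatively compact in $E'$, and on it $dd^c\psi\le Cn^3\Omega$. The comparison principle gives
$$\nu_N(E)\le Cn^{12}M^4d_N^{-1}\int_{E'}\Omega^4 .\tag{9.1}$$
As $f^{\pm1}$ are polynomial and $J_N$ omits only $o(N)$ times, Lemma 9.1 shows that the $\nu_N$-average of $\log M$ is $o(N)$.

Next we use the Yomdin–Gromov lemma [Y, G]. Suppose a set is covered by charts from $[0,1]^8$ whose derivatives up to order $q$ are at most $1$. After applying a map whose derivatives up to order $q$ are at most $K\ge1$, the part landing in a fixed ball is covered by at most $c_qK^{8/q}$ times as many such charts. The first ball meets $\mathcal R$ in boundedly many charts.

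Divide $J_N$ into blocks of $k$ steps. If all cells in a block are small, apply the lemma to $f^k$ in the rescaled coordinates. By the choice of $\delta$ its higher derivatives are at most $1$, so $\log K\le C\sum(1+u_j)$, summed over the block. In any other block apply the lemma to each step, with $\log K\le C(1+u_j)+\log(1/\delta)$. For $x\in E$ we obtain
$$\log\int_{E'}\Omega^4\le o(N)+\frac{n\log c_q}{k}+\frac Cq\sum_{j\in J_N}(1+u_j(x))+C_{q,k}\log R\cdot\#\{j\in J_N:\|f^jx\|\ge R\}.$$

Insert this in (9.1) and integrate $-\log\nu_N(E)$ against $\nu_N$. The index of the shell has bounded mean by Lemma 9.1, so the entropies of our countable partition and of its finite refinements pass to the limit. Misiurewicz's subadditivity argument from the proof of the variational principle therefore gives
$$h_\mu(f)\ge\log\Lambda-\frac{\log c_q}{k}-\frac Cq-C_{q,k}\log R\cdot\mu(\|x\|\ge R).$$
The last term tends to $0$ as $R\to\infty$, since $u_0$ is integrable. Let $R\to\infty$, then $k\to\infty$, and then $q\to\infty$. $\square$

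*Proof of Theorem 2.1(2).* Regard $f$ as a birational map of a smooth compactification of $\mathcal R$. By [DNT], the number of isolated periodic points, counted with multiplicity, grows at most at the rate of the largest dynamical degree. This gives the upper bound $\Lambda$.

For the lower bound, let $\theta$ be algebraic. By Lemma 9.2 there are ergodic components of $\mu$ that integrate $u_0$ and have entropy at least $\log\Lambda-\eta>\log\lambda$, for arbitrarily small $\eta>0$. They integrate the logarithm of the distance to the boundary, which contains the critical and indeterminacy sets of $f^{\pm1}$.

De Thélin [dT] proves that such a measure, having entropy above $\log\lambda_1$ and $\log\lambda_3$, has two positive and two negative Lyapunov exponents. Katok's closing lemma and horseshoe theorem hold for such measures by De Thélin and Nguyen Van Sang [dTN] (see also [LZ, §3]). They provide saddle periodic points in $\mathcal R$ whose upper exponential growth rate is at least the entropy. Letting $\eta\to0$ gives the lower bound.

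Finally let $\theta\notin\mathbf{Wall}$ be arbitrary. Its Zariski closure over $\mathbb Q$ contains an algebraic point $\theta_0\notin\mathbf{Wall}$. At a fixed point of $f^N$ with no multiplier equal to $1$, the fixed point scheme is étale over the parameter space. So the parameters having at least a given number of such points form a Zariski open set defined over $\mathbb Q$. If this set contains $\theta_0$, it contains $\theta$. Since $\Lambda$ does not depend on the parameter, the lower bound holds at $\theta$. This completes the proof of Theorem 2.1. $\square$

The curve graph has thus taken over the role that the finite-dimensional cohomology of the cubic surface plays for Painlevé VI. The stack was available because the link of a curve on the five-punctured sphere is a Farey graph. For Garnier systems in three or more variables, we do not know whether every pseudo-Anosov loop is cohomologically hyperbolic, or whether its dynamical degrees are algebraic.
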